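\documentclass[12pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The Minimal Entropy Problem for K\"ahler Metrics\\ on Compact Quotients of Bounded Symmetric Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact quotient of an irreducible bounded symmetric domain of rank at least two which is not a Lie ball. We prove that the locally symmetric metric is, up to scale, the only minimizer of the normalized volume entropy among all K\"ahler metrics on compact manifolds homotopy equivalent to $M$. This settles the K\"ahler case of the minimal entropy conjecture for these spaces, which include the quotients of the Siegel spaces of degree at least three and of both exceptional domains. The entropy defect controls the $L^1$ distance to the symmetric metric, with a constant independent of the lattice. We also prove that the symmetric metric is the only maximizer of the bottom of the spectrum of the universal cover.
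\end{abstract}

\section{Introduction and main result}

Let $(N,g)$ be a compact Riemannian manifold with universal cover $\widetilde N$. Its volume entropy and its normalized entropy are
$$
h(g)=\lim_{R\to\infty}\frac1R\log\Vol B_{\widetilde N}(x,R),\qquad
\Ent(N,g)=h(g)^{\dim_{\R}N}\Vol(N,g).
$$
Besson, Courtois and Gallot \cite{BCG2} showed that a locally symmetric metric of negative curvature minimizes $\Ent$ (see also \cite{R} for the Cayley plane). The minimal entropy conjecture, which originates in the work of Katok \cite{K} and Gromov \cite{G}, predicts the same for quotients of all irreducible symmetric spaces of noncompact type.

Our purpose is to prove this conjecture in higher rank for K\"ahler metrics. We first introduce some notation; details are in Section 2.

Let $\D=G/K$ be a bounded symmetric domain of complex dimension $n$, where $G$ is the identity component of its automorphism group. Let $g_0$ be a $G$-invariant metric on $\D$, with K\"ahler form $\omega_0$ and entropy $h_0$. Let $\Gamma$ be a torsion-free cocompact lattice in $G$ and put $M=\Gamma\backslash\D$. We denote by $\lambda_0(g)$ the bottom of the $L^2$ spectrum of the Laplacian of $g$ on the universal cover. For the symmetric metric, $4\lambda_0(g_0)=h_0^2$.

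For surfaces the conjecture was proved by Katok \cite{K}, who compared metrics within a conformal class. In higher rank, the symmetric metric is known to minimize the entropy in its conformal class, see \cite{BCG1} and Knieper \cite{Kn}. Connell and Farb \cite{CF1} treated products of rank one spaces without factors of dimension two, and Merlin \cite{Me} treated products of hyperbolic planes. For irreducible spaces of higher rank, the barycenter method of \cite{CF2} gives lower bounds for $\Ent$ whose constants are not sharp.

Here is our main result.

\begin{theorem}\label{main}
Suppose that $\D$ is irreducible, has rank at least two, and is not a Lie ball. Let $(N,g)$ be a compact K\"ahler manifold homotopy equivalent to $M$, scaled so that $\Vol(N,g)=\Vol(M,g_0)$. Then
\begin{equation}\label{chain}
4\lambda_0(g)\le h_0^2\le h(g)^2 .
\end{equation}
Each of the two inequalities is an equality if and only if $(N,g)$ is isometric to $(M,g_0)$.
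\end{theorem}

The domains concerned are
\begin{equation}\label{list}
\mathrm{I}_{p,q}\ (2\le p\le q,\ q\ge3),\qquad \mathrm{II}_m\ (m\ge5),\qquad \mathrm{III}_m\ (m\ge3),\qquad \mathrm{V},\qquad \mathrm{VI}.
\end{equation}
No condition is imposed on the curvature of $g$ or on its distance from $g_0$. Since $n\ge2$, a K\"ahler metric conformal to $g_0$ is a constant multiple of $g_0$. So the metrics considered here meet the conformal class only in the trivial way.

Theorem \ref{main} will be deduced from the next statement, which holds for all bounded symmetric domains.

\begin{theorem}\label{class}
Let $\D$ be any bounded symmetric domain, and let $g$ be a K\"ahler metric on $M$ whose K\"ahler form is cohomologous to $\omega_0$.

(i) The inequalities \eqref{chain} hold, and both are strict unless $g=g_0$.

(ii) If $\D$ is irreducible, there is a constant $C$ depending only on $\D$ such that
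\begin{equation}\label{stab}
\frac1{\Vol(M,g_0)}\int_M|g-g_0|_{g_0}\,dv_0\le C\left(1-\frac{h_0}{h(g)}\right)^{1/2}.
\end{equation}
\end{theorem}

Let us describe the proof. The volume growth of $\D$ takes place along one $G$-orbit of unit vectors, the orbit of the direction of $\rho$. If $L(g)$ is the mean $g$-length of these vectors, then $h(g)\ge h_0/L(g)$ (Proposition \ref{katok}). The mean of the \emph{squared} lengths turns out to depend only on the K\"ahler class (Proposition \ref{mean}). In the class of $\omega_0$ it equals one, so that $1-L(g)$ is the integral of a square. A dual averaging argument bounds $\lambda_0(g)$ by the lowest eigenvalue of a Schr\"odinger operator on $M$, whose potential again has a cohomological mean. Finally, for the domains \eqref{list}, strong rigidity and a vanishing theorem for $(1,1)$-classes reduce Theorem \ref{main} to Theorem \ref{class}.

\subsection{Consequences}

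Let $h_{\rm top}(g)$ be the topological entropy of the geodesic flow.

\begin{corollary}
Let $(N,g)$ be as in Theorem \ref{main}.

(i) We have $h_{\rm top}(g)\ge h_{\rm top}(g_0)$, with equality if and only if $(N,g)$ is isometric to $(M,g_0)$.

(ii) We have $4\lambda_0(g)=h(g)^2$ if and only if $(N,g)$ is isometric to $(M,g_0)$.
\end{corollary}

\noindent\textbf{Proof.} By Manning \cite{M}, $h_{\rm top}\ge h$ for every metric, with equality in nonpositive curvature. Both assertions now follow from \eqref{chain} and its equality cases. \hfill$\square$

\medskip
For a reducible domain the symmetric metrics themselves have different normalized entropies. Write $\D=\D_1\times\dots\times\D_s$ with irreducible factors, and accordingly $g_0=\sum g_j$ and $\omega_0=\sum\omega_j$. Let $n_j$ and $h_j$ be the complex dimension and the entropy of $(\D_j,g_j)$.

\begin{corollary}
Let $\D$ be any bounded symmetric domain of rank at least three, and suppose that the lattice $\Gamma$ is irreducible. Then every K\"ahler metric $g$ on the complex manifold $M$ satisfies
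$$
\Ent(M,g)\ge n^n\prod_{j=1}^s\Big(\frac{h_j^2}{n_j}\Big)^{n_j}\Vol(M,g_0).
$$
Equality holds if and only if $g$ is a constant multiple of $\sum_j(h_j^2/n_j)g_j$.
\end{corollary}

\noindent\textbf{Proof.} By Theorem \ref{rank} below, the K\"ahler form $\omega$ of $g$ is cohomologous to $\sum a_j\omega_j$ for some real numbers $a_j$. Pairing with the parallel form $\omega_j$ and integrating shows that $a_j>0$. The metrics $g$ and $g'=\sum a_jg_j$ have the same volume. Theorem \ref{class}, applied with $g'$ in place of $g_0$, gives
$$
\Ent(M,g)\ge\Ent(M,g')=\Big(\sum_j\frac{h_j^2}{a_j}\Big)^n\prod_ja_j^{n_j}\,\Vol(M,g_0),
$$
with equality only for $g=g'$. Now apply the inequality of arithmetic and geometric means to the numbers $h_j^2/(n_ja_j)$, with weights $n_j/n$. \hfill$\square$

\begin{remark}
We do not prove the conjecture for arbitrary Riemannian metrics. For quotients of Lie balls we prove it only for K\"ahler metrics whose class is proportional to $[\omega_0]$. In the other classes, Propositions \ref{mean} and \ref{katok} give
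$$
h(g)^2\int_M\omega\wedge\omega_0^{n-1}\ge h_0^2\int_M\omega_0^n,
$$
which is weaker than the conjectured inequality.
\end{remark}

We should also say where the ingredients come from. Proposition \ref{katok} is Katok's comparison argument \cite{K}, applied to the measure of maximal entropy that Knieper \cite{Kn} used for the conformal problem in higher rank. We include a direct proof. The use of energies that are constant on a K\"ahler class is familiar from the eigenvalue estimate of Bourguignon, Li and Yau \cite{BLY}. For comparisons between the bottom of the spectrum and the entropies in negative curvature, see Ledrappier \cite{L}. The results of Siu, Borel--Wallach and Vogan--Zuckerman are quoted without proof.

The paper is arranged as follows. Section 2 fixes the notation. Section 3 recalls the rigidity and vanishing theorems, and determines the K\"ahler classes of $M$. Section 4 introduces the two traces on which the proof rests. The entropy is estimated in Section 5 and the bottom of the spectrum in Section 6. Section 7 completes the proofs.

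\section{Preliminaries and notations}

We refer to \cite{H} and \cite{Lo} for the facts collected here.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. We identify $\mathfrak p$ with the tangent space at $o=eK$, with the inner product $g_0$ and the complex structure $J$. The decomposition of $\D$ gives $\mathfrak p=\mathfrak p_1\oplus\dots\oplus\mathfrak p_s$. The real $K$-modules $\mathfrak p_j$ are irreducible, nontrivial and pairwise inequivalent. Hence $\mathfrak p$ has no nonzero $K$-fixed vector, and every $K$-invariant symmetric bilinear form on $\mathfrak p$ is a linear combination of the $g_j$.

A Hermitian metric $g$ and its form $\omega$ are related by $g(v,v)=\omega(v,Jv)$. Its volume element is $dv_g=\omega^n/n!$, and we write $dv_0$ for that of $g_0$. Objects on $M$ are identified with their lifts to $\D$.

\subsection{The roots}

Let $\mathfrak a\subset\mathfrak p$ be maximal abelian. Let $\Sigma^+$ be a system of positive restricted roots, with multiplicities $m_\alpha$ and open chamber $\mathfrak a^+$, and put $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. In the polar coordinates $k\exp(H)\cdot o$ we have
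\begin{equation}\label{polar}
dv_0=c\prod_{\alpha\in\Sigma^+}(\sinh\alpha(H))^{m_\alpha}\,dk\,dH,\qquad H\in\mathfrak a^+,
\end{equation}
where $c>0$ and $dk$ is the Haar probability measure of $K$. One has
$$
h_0=2|\rho|,\qquad h_0^2=\sum_jh_j^2,\qquad \lambda_0(\D_j,g_j)=h_j^2/4 .
$$
Let $H_0\in\mathfrak a$ be the unit vector with $2\rho(H_0)=h_0$. It lies in the open chamber $\mathfrak a^+$, and its component in $\mathfrak p_j$ has length $h_j/h_0$.

Let $\mathfrak t\subset\mathfrak k$ be a Cartan subalgebra. Let $\Phi^+$ be the set of weights of $\mathfrak t$ in the complex $K$-module $(\mathfrak p,J)\simeq\mathfrak p_+$, that is, the set of positive noncompact roots.

Suppose now that $\D$ is irreducible of rank $r$. Then $\mathfrak a$ can be chosen with an orthogonal basis $E_1,\dots,E_r$ consisting of root vectors for the strongly orthogonal roots, with the following properties.
\begin{itemize}
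\item[(a)] $E_r$ is a highest weight vector of the irreducible $K$-module $\mathfrak p_+$.
\item[(b)] Every permutation of the $E_j$ is realized by an element of $K$, and so is every substitution $E_j\mapsto e^{i\theta_j}E_j$.
\item[(c)] $H_0=\sum t_jE_j$ with $0<t_1<\dots<t_r$.
\end{itemize}

\section{K\"ahler classes on compact quotients}

We need three known results. The first is Siu's strong rigidity theorem.

\begin{theorem}[\cite{S1,S2}]\label{siu}
Let $\D$ be irreducible of complex dimension at least two. Every compact K\"ahler manifold homotopy equivalent to $M$ is biholomorphic or conjugate biholomorphic to $M$.
\end{theorem}

\begin{theorem}[{\cite[Chapter VII, \S4]{BW}}]\label{rank}
If $\Gamma$ is irreducible and $d$ is less than the rank of $\D$, then every class in $H^d(M,\R)$ is represented by a $G$-invariant form.
\end{theorem}

The $G$-invariant $2$-forms are the linear combinations of the $\omega_j$. For $x\in i\mathfrak t$ put
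$$
R^\pm(x)=\#\{\beta\in\Phi^+:\ \pm\beta(x)>0\}.
$$
By Vogan and Zuckerman \cite[\S\S5--6]{VZ}, an irreducible unitary representation with nonzero $(\mathfrak g,K)$-cohomology is a module $A_{\mathfrak q}$ attached to some $x\in i\mathfrak t$. Its cohomology lies in the bidegrees $(R^+(x)+k,R^-(x)+k)$ with $k\ge0$, and it is the trivial representation when $R^+(x)=R^-(x)=0$. Together with Matsushima's formula \cite[Chapter VII]{BW}, this gives the third result.

\begin{theorem}\label{vz}
If no $x\in i\mathfrak t$ satisfies $R^+(x)=R^-(x)=1$, then every class in $H^{1,1}(M)$ is represented by a $G$-invariant form.
\end{theorem}

We check this condition for our domains.

\begin{proposition}\label{h11}
If $\D$ is one of the domains \eqref{list}, then $H^{1,1}(M,\R)=\R[\omega_0]$.
\end{proposition}

\noindent\textbf{Proof.} Suppose that $R^+(x)=R^-(x)=1$. Then exactly two of the numbers $\beta(x)$, $\beta\in\Phi^+$, are nonzero.

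For $\mathrm I_{p,q}$ these numbers are $a_i-b_j$, with $1\le i\le p$ and $1\le j\le q$. If the $a_i$ are not all equal, each $j$ gives a nonzero number, so there are at least $q\ge3$ of them. If the $a_i$ are all equal, then $R^+(x)$ is a multiple of $p\ge2$. Both cases are impossible.

For $\mathrm{II}_m$ the numbers are $x_i+x_j$ with $i<j$. For $m\ge5$, the complete graph on $m$ vertices with two edges removed is connected and contains a triangle. The vanishing of $x_i+x_j$ on its edges forces $x=0$, a contradiction.

For $\mathrm{III}_m$ the numbers are $x_i+x_j$ with $i\le j$. If exactly $k\ge1$ of the $x_i$ are nonzero, then at least $k+k(m-k)\ge m\ge3$ of these numbers are nonzero.

For $\mathrm V$ and $\mathrm{VI}$ put $l=\dim\mathfrak t$, so that $(n,l)$ is $(16,6)$ or $(27,7)$. The vectors $(\beta(x))_{\beta\in\Phi^+}$, $x\in i\mathfrak t$, form an $l$-dimensional subspace of $\R^{\Phi^+}$. It is invariant under the Weyl group of $K$, which acts transitively on $\Phi^+$. So all diagonal entries of the orthogonal projection onto this subspace equal $l/n$. By the Cauchy--Schwarz inequality,
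$$
\beta(x)^2\le\frac ln\sum_{\beta'\in\Phi^+}\beta'(x)^2\qquad(\beta\in\Phi^+).
$$
Summing over the two nonzero terms gives $n\le2l$, which is false in both cases.

The proposition now follows from Theorem \ref{vz}. \hfill$\square$

\section{The two traces of a K\"ahler metric}

Put
$$
c_j=\frac{h_j^2}{n_jh_0^2},\qquad \chi=\sum_jc_j\omega_j .
$$
The form $\chi$ is positive and parallel for $g_0$, and $\sum n_jc_j=1$.

\subsection{The trace along the directions of maximal growth}

For a real $(1,1)$-form $\sigma$ define
$$
\Lambda\sigma=\langle\sigma,\chi\rangle_{g_0}=\sum_jc_j\sum_{k=1}^{n_j}\sigma(e_{jk},Je_{jk}),
$$
where $(e_{jk},Je_{jk})_k$ is a $g_0$-orthonormal basis tangent to $\D_j$. Then $\Lambda\omega_0=1$. The operator $\varphi\mapsto\Lambda(i\partial\bar\partial\varphi)$ is a combination of the Laplacians of the factors with positive coefficients. In particular it is elliptic.

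Let $\mu$ be the $G$-invariant probability measure on $\Gamma\backslash G$. For $a\in G$ put
$$
v(a)=a_*H_0\in T_{a\cdot o}\D .
$$
If $g$ is a metric on $M$, then $|v(a)|_g$ is a function on $\Gamma\backslash G$.

\begin{proposition}\label{mean}
Let $g$ be a K\"ahler metric on $M$ with form $\omega$. Then
\begin{equation}\label{kav}
\int_K|v(ak)|_g^2\,dk=(\Lambda\omega)(a\cdot o)\qquad(a\in G).
\end{equation}
If $[\omega]=[\omega_0]$, then
\begin{equation}\label{one}
\int_{\Gamma\backslash G}|v|_g^2\,d\mu=\frac1{\Vol(M,g_0)}\int_M\Lambda\omega\,dv_0=1 .
\end{equation}
\end{proposition}

\noindent\textbf{Proof.} The symmetric tensor $\int_K(kH_0)\otimes(kH_0)\,dk$ is $K$-invariant. So it is block diagonal, and scalar on each $\mathfrak p_j$. Its trace on $\mathfrak p_j$ is $h_j^2/h_0^2$, so the scalar is $c_j/2$. The trace of $a^*g$ on $\mathfrak p_j$ is $2\sum_k\omega(e_{jk},Je_{jk})$. This proves \eqref{kav}.

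The image of $\mu$ in $M$ is the normalized volume, which gives the first equality in \eqref{one}. The parallel form $\chi$ is coclosed, hence $L^2$-orthogonal to the exact form $\omega-\omega_0$. This gives the second equality. \hfill$\square$

\subsection{The dual trace}

For a K\"ahler form $\omega$ put
$$
q_\omega=\tr_\omega\chi=n\,\frac{\chi\wedge\omega^{n-1}}{\omega^n}.
$$
Then $q_{\omega_0}=1$. If $[\omega]=[\omega_0]$, Stokes' theorem gives
\begin{equation}\label{qmean}
\int_Mq_\omega\,dv_g=\Vol(M,g_0)=\Vol(M,g).
\end{equation}
Each of the two traces characterizes the symmetric metric in its class.

\begin{lemma}\label{unique}
Let $\omega$ be a K\"ahler form with $[\omega]=[\omega_0]$. If $\Lambda\omega\equiv1$, or if $q_\omega\equiv1$, then $\omega=\omega_0$.
\end{lemma}

\noindent\textbf{Proof.} Write $\omega=\omega_0+i\partial\bar\partial\varphi$ with $\varphi\in C^\infty(M)$ real. If $\Lambda\omega\equiv1$, then $\Lambda(i\partial\bar\partial\varphi)=0$, and $\varphi$ is constant by the maximum principle.

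Suppose that $q_\omega\equiv1$. At a given point, let $A$ and $B$ be the positive Hermitian matrices of $\omega$ and $\chi$ in an $\omega_0$-unitary frame. Since $\tr B=1$ and $A+A^{-1}\ge2I$, we have
$$
\Lambda\omega+q_\omega=\tr\big(B(A+A^{-1})\big)\ge2 .
$$
Thus $\Lambda\omega\ge1$ everywhere. By \eqref{one}, $\Lambda\omega\equiv1$, and the first case applies. \hfill$\square$

\section{The lower bound for the entropy}

For a Riemannian metric $g$ on $M$ put
$$
L(g)=\int_{\Gamma\backslash G}|v|_g\,d\mu .
$$

\begin{proposition}\label{katok}
Every Riemannian metric $g$ on $M$ satisfies $h(g)\ge h_0/L(g)$.
\end{proposition}

\noindent\textbf{Proof.} Write $L=L(g)$ and fix $\varepsilon>0$. The curve $t\mapsto a\exp(tH_0)\cdot o$, $0\le t\le T$, has $g$-length
$$
\ell_T(a)=\int_0^T|v(a\exp tH_0)|_g\,dt .
$$
Since $\mu$ is invariant under right translations, $\int\ell_T\,d\mu=TL$. By Markov's inequality, the set $\{\ell_T\le T(L+\varepsilon)\}$ has $\mu$-measure at least $\delta=\varepsilon/(L+\varepsilon)$.

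Fix a compact set $Q\subset G$ with $\Gamma Q=G$. By Fubini's theorem there is $a_T\in Q$ such that
$$
K_T=\{k\in K:\ \ell_T(a_Tk)\le T(L+\varepsilon)\}
$$
has Haar measure at least $\delta$. Consider the set
$$
U_T=\{a_Tk\exp(TH_0+H)\cdot o:\ k\in K_T,\ H\in\mathfrak a,\ |H|\le1\}.
$$
As $H_0\in\mathfrak a^+$, for large $T$ we have $\alpha(TH_0+H)\ge1$ for all $\alpha\in\Sigma^+$ and $|H|\le1$. Then \eqref{polar} gives
$$
\Vol(U_T,g_0)\ge c'\delta\,e^{2\rho(TH_0)}=c'\delta\,e^{h_0T},
$$
with $c'>0$ independent of $T$.

The point $a_Tk\exp(TH_0+H)\cdot o$ is at $g_0$-distance at most one from $a_Tk\exp(TH_0)\cdot o$. The metrics $g$ and $g_0$ are uniformly equivalent on $\D$, and $a_T\cdot o$ stays in a compact set. Hence there are constants $C',c''>0$, independent of $T$, such that $U_T\subset B_g(o,T(L+\varepsilon)+C')$ and
$$
\Vol_gB_g\big(o,T(L+\varepsilon)+C'\big)\ge c''\delta\,e^{h_0T}.
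$$
Letting $T\to\infty$ gives $h(g)\ge h_0/(L+\varepsilon)$. Finally let $\varepsilon\to0$. \hfill$\square$

\begin{proposition}\label{defect}
Let $g$ be a K\"ahler metric on $M$ with $[\omega]=[\omega_0]$. Then
\begin{equation}\label{square}
\int_{\Gamma\backslash G}(|v|_g-1)^2\,d\mu\le2\left(1-\frac{h_0}{h(g)}\right).
\end{equation}
In particular $h(g)\ge h_0$, with equality only for $g=g_0$.
\end{proposition}

\noindent\textbf{Proof.} By \eqref{one}, the left side of \eqref{square} equals $2-2L(g)$. By Proposition \ref{katok}, $L(g)\ge h_0/h(g)$. This proves \eqref{square}.

If $h(g)=h_0$, the continuous function $|v|_g$ is identically one. Then $\Lambda\omega\equiv1$ by \eqref{kav}, and $g=g_0$ by Lemma \ref{unique}. \hfill$\square$

\medskip
The left side of \eqref{square} involves only one orbit of directions. For an irreducible domain this orbit determines a Hermitian metric.

\begin{lemma}\label{orbit}
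Let $\D$ be irreducible. There is a constant $C_1$, depending only on $\D$, such that every Hermitian quadratic form $A$ on $(\mathfrak p,J)$ satisfies
$$
|A|_{g_0}\le C_1\int_K|A(kH_0)|\,dk .
$$
\end{lemma}

\noindent\textbf{Proof.} The integral is a seminorm on a finite-dimensional space, so it is enough to show that it is a norm. Suppose that $A$ vanishes on $K\cdot H_0$, and fix $k\in K$. By (b) and (c) of Section 2,
$$
A\Big(\sum_je^{i\theta_j}t_{\pi(j)}\,kE_j\Big)=0
$$
for all $\theta\in\R^r$ and all permutations $\pi$. Averaging over $\theta$ gives
$$
\sum_jt_{\pi(j)}^2A(kE_j)=0 .
$$
Compare the identity permutation with a transposition. Since the $t_j^2$ are distinct, all the numbers $A(kE_j)$ are equal, and hence zero. So $A(kE_r)=0$ for every $k\in K$.

Regard $A$ as a linear form on $\mathfrak p_+\otimes\overline{\mathfrak p_+}$. It vanishes on the $K$-submodule generated by $E_r\otimes\overline{E_r}$. By (a), this vector is the tensor product of a highest weight vector and a lowest weight vector of two irreducible modules. Such a vector generates the whole tensor product. Therefore $A=0$. \hfill$\square$

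\section{The bottom of the spectrum}

We now average test functions over $\Gamma\backslash G$.

\begin{proposition}\label{schr}
Let $g$ be a K\"ahler metric on $M$ with form $\omega$. For every real $\psi\in C^\infty(M)$,
\begin{equation}\label{rayleigh}
\lambda_0(g)\int_M\psi^2\,dv_g\le\int_M\Big(|d\psi|_g^2+\frac{h_0^2}4\,q_\omega\psi^2\Big)dv_g .
\end{equation}
\end{proposition}

\noindent\textbf{Proof.} For each $j$ choose a compactly supported, $K$-invariant, real Lipschitz function $f_j$ on $\D_j$ with $\int f_j^2=1$, and put $e_j=\int|df_j|^2$. The number $e_j$ can be taken arbitrarily close to $h_j^2/4$. Indeed, replacing a test function $u$ by $(\int_Ku(kx)^2dk)^{1/2}$ preserves its $L^2$ norm and does not increase its energy.

Put $f=\prod f_j$ and $f_a(x)=f(a^{-1}x)$ for $a\in G$. Normalize the Haar measure of $G$ so that it projects to $dv_0$. For every $x\in\D$ we then have
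\begin{equation}\label{moments}
\int_Gf_a^2\,da=1,\qquad \int_Gf_a\,df_a\,da=0,\qquad
\int_Gdf_a\otimes df_a\,da=\sum_j\frac{e_j}{2n_j}\,g_j ,
\end{equation}
the integrands being evaluated at $x$. The first identity holds because $G$ is unimodular. The other two integrals are invariant under the stabilizer of $x$. So the second vanishes, and the third is a combination of the $g_j$, whose coefficients are found by taking the trace on each factor.

By the definition of $\lambda_0(g)$, for each $a\in G$,
$$
\lambda_0(g)\int_{\D}(\psi f_a)^2\,dv_g\le\int_{\D}|d(\psi f_a)|_g^2\,dv_g .
$$
Both integrands are invariant under $(a,x)\mapsto(\gamma a,\gamma x)$, $\gamma\in\Gamma$. We integrate over $a\in\Gamma\backslash G$ and use the unfolding identity $\int_{\Gamma\backslash G}\int_{\D}=\int_M\int_G$. By \eqref{moments} and the relation $\tr_gg_j=2\tr_\omega\omega_j$, we obtain
$$
\lambda_0(g)\int_M\psi^2\,dv_g\le\int_M\Big(|d\psi|_g^2+\psi^2\sum_j\frac{e_j}{n_j}\tr_\omega\omega_j\Big)dv_g .
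$$
As $e_j\to h_j^2/4$, the sum tends uniformly to $\frac14h_0^2q_\omega$. \hfill$\square$

\begin{proposition}\label{bottom}
Let $g$ be a K\"ahler metric on $M$ with $[\omega]=[\omega_0]$. Then $4\lambda_0(g)\le h_0^2$, with equality only for $g=g_0$.
\end{proposition}

\noindent\textbf{Proof.} The inequality follows from \eqref{rayleigh} with $\psi=1$ and from \eqref{qmean}.

Suppose that $4\lambda_0(g)=h_0^2$. By \eqref{rayleigh}, the quadratic form
$$
\psi\longmapsto\int_M\Big(|d\psi|_g^2+\frac{h_0^2}4(q_\omega-1)\psi^2\Big)dv_g
$$
is nonnegative, and it vanishes at $\psi=1$. Its first variation at $\psi=1$ is therefore zero. This means that $\int_M(q_\omega-1)\psi\,dv_g=0$ for all $\psi$. Hence $q_\omega\equiv1$, and $g=g_0$ by Lemma \ref{unique}. \hfill$\square$

\section{Proof of the main results}

\noindent\textbf{Proof of Theorem \ref{class}.} Part (i) is contained in Propositions \ref{defect} and \ref{bottom}.

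For (ii), apply Lemma \ref{orbit} to the Hermitian form $a^*(g-g_0)$ on $\mathfrak p$, and integrate over $a\in\Gamma\backslash G$. With the Cauchy--Schwarz inequality this gives
\begin{align*}
\frac1{\Vol(M,g_0)}\int_M|g-g_0|_{g_0}\,dv_0
&\le C_1\int_{\Gamma\backslash G}\big||v|_g^2-1\big|\,d\mu\\
&\le C_1\,\big\||v|_g+1\big\|_{L^2(\mu)}\,\big\||v|_g-1\big\|_{L^2(\mu)} .
\end{align*}
The first norm is at most $2$ by \eqref{one}, and the second is bounded by \eqref{square}. So \eqref{stab} holds with $C=2\sqrt2\,C_1$, which does not depend on $\Gamma$. \hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.} A metric which is K\"ahler for $J$ is also K\"ahler for $-J$. By Theorem \ref{siu} we may therefore assume that $N=M$ as a complex manifold.

By Proposition \ref{h11}, the K\"ahler form of $g$ satisfies $[\omega]=a[\omega_0]$ for some real $a$. We have $a>0$, because $\int_M\omega\wedge\omega_0^{n-1}>0$. Since $\Vol(M,g)=a^n\Vol(M,g_0)$, our normalization forces $a=1$.

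Theorem \ref{class} now gives \eqref{chain}, and shows that either equality implies $g=g_0$. Conversely, if $(N,g)$ is isometric to $(M,g_0)$, then $4\lambda_0(g)=h_0^2=h(g)^2$. \hfill$\square$

\end{document}
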